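\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\bc}{bc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}

\title[Complemented subspaces without bases]{Banach--Mazur distance to spaces with a basis, and complemented subspaces of unconditional spaces}
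\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gluskin's random spaces are far from the cross-polytope, and even from every space with a monotone basis. We show that the second phenomenon survives inside spaces with unconditional structure. For $0<\varepsilon\le1$ and all large $n$ there is an $n$-dimensional space $X$, $(1+\varepsilon)$-complemented in a space with a $1$-unconditional basis, such that
$$
d_{\mathrm{BM}}(X,Y)\ge n^{c\varepsilon}\quad\text{for every $Y$ with a monotone basis.}
$$
We also construct a uniformly convex space with a $1$-unconditional basis and a $(1+\varepsilon)$-complemented subspace that has no Schauder basis, and not even a finite-dimensional decomposition. Both results hold for real and for complex scalars.

The ambient norm is a lattice version of a Gluskin polytope, indexed by a four-dimensional grid. Its randomness forces every bounded operator to be almost local outside a set with no long connected pieces. Bounded projections then carry an integer index which perturbations of small rank cannot change. The subspace is the range of a convolution projection with nonzero second Chern number.
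\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Banach--Mazur distance $d_{\mathrm{BM}}(X,Y)$ is the infimum of $\|u\|\|u^{-1}\|$ over all isomorphisms $u:X\to Y$. We study the distance from $X$ to a whole class of spaces.

\begin{definition}[Basis constant]
The constant of a basis is the supremum of the norms of its partial sum projections. The basis is \emph{monotone} if this constant is $1$. For a finite-dimensional space $X$, let $\bc(X)$ be the infimum of the constants of its bases. Equivalently,
$$
\bc(X)=\inf\{d_{\mathrm{BM}}(X,Y): Y\text{ has a monotone basis}\}.
$$
\end{definition}

Thus $\bc(X)$ bounds from below the distance from the unit ball of $X$ to the cross-polytope, to the cube, and to every other unconditional body.

The lower bounds on the largest distance to the cross-polytope obtained by Szarek~\cite{Szarek1990}, Tikhomirov~\cite{Tikhomirov} and Friedland~\cite{Friedland47} all come from Gluskin's random polytopes. The exponent in that problem is now known. Friedland, Naor and Youssef~\cite{FNY} proved the upper bound $Cn^{2/3}$, and Friedland~\cite{Friedland23} the lower bound $cn^{2/3}(\log n)^{-5/6}$.

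One of the first uses of these polytopes was to rule out bases altogether. Gluskin~\cite{Gluskin} and Szarek~\cite{Szarek1983} showed that $\bc(X)$ is unbounded, and Szarek reached the optimal order $\sqrt n$. He later assembled such spaces into a superreflexive space with the bounded approximation property and no basis~\cite{Szarek1987}. That space has a finite-dimensional decomposition (FDD). An unpublished example of Read, described in~\cite{Casazza}, has the bounded approximation property and no FDD. Every separable space with this property is complemented in a space with a basis~\cite{JRZ,Pelczynski}, so complemented subspaces do not inherit bases.

It is natural to expect more when the ambient basis is \emph{unconditional}. A classical problem asks whether a complemented subspace then has an unconditional basis; see \cite[Problem 1.d.5]{LT1} and the recent survey~\cite{HT}. Two results point in this direction. Complemented subspaces of $L_p$, $1<p<\infty$, have bases~\cite{JRZ}. Over $\C$, a $1$-complemented subspace of a space with a $1$-unconditional basis again has such a basis~\cite{KW}.

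We prove that no basis of any kind need survive once the projection is allowed norm $1+\varepsilon$. Scalars may be real or complex throughout.

\begin{theorem}\label{thm:finite}
There is a universal $c>0$ with the following property. Let $0<\varepsilon\le1$ and $n\ge n_0(\varepsilon)$. There are a space $L$ of dimension at most $2n$ with a $1$-unconditional basis, and a projection $P$ on $L$ of rank $n$, such that
$$
\|P\|\le1+\varepsilon\qquad\text{and}\qquad \bc(PL)\ge n^{c\varepsilon}.
$$
\end{theorem}

\begin{theorem}\label{thm:infinite}
For every $\varepsilon>0$ there are a uniformly convex Banach space $L$ with a $1$-unconditional basis, and a projection $P$ on $L$ with $\|P\|\le1+\varepsilon$, such that no sequence of finite rank projections on $PL$ converges pointwise to the identity.
\end{theorem}

\begin{corollary}
A complemented subspace of a space with an unconditional basis can fail to have a Schauder basis, an FDD, and the $\pi$-property. There is a separable uniformly convex space with the bounded approximation property and no FDD.
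\end{corollary}

\begin{proof}
In a separable space, each of the three properties provides a sequence of projections of the kind excluded by Theorem~\ref{thm:infinite}. The bounded approximation property passes to complemented subspaces.
\end{proof}

By~\cite{KW}, one cannot take $\varepsilon=0$ in the complex case. The theorems give in particular a negative answer to \cite[Problem 1.d.5]{LT1}, but we claim no priority for that weaker conclusion. Our point is the absence of \emph{conditional} bases and decompositions, for which we know of no earlier example in this setting. We have not tried to optimize the exponent in Theorem~\ref{thm:finite}.

\subsection*{New ingredients}

The arguments of Gluskin and Szarek show that every bounded operator is close, in a weak sense, to a multiple of the identity. This is false in a space with an unconditional basis, where all diagonal operators are bounded. We replace it by two statements.

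\subsubsection*{Random lattices on which operators are almost local.}
The coordinates are placed on a four-dimensional grid, and the norm is a supremum of slowly varying random weighted Euclidean norms. Short translations are bounded. On the other hand, the long-range part of \emph{any} bounded operator is negligible off a set which contains no long path. The probabilistic step uses a net of tests and cubically many random objects. It is modelled on the discretization and powering scheme of \cite{Szarek1990,Tikhomirov,Friedland47}.

\subsubsection*{An index which small rank cannot change.}
An almost local projection has a local Chern number, which is constant along paths avoiding the exceptional set. Planar topology makes it a single integer attached to the projection.

The underlying principle comes from mathematical physics, where a nonzero Chern number obstructs localized Wannier bases~\cite{Thouless}. Our index is a version of the Bott index of almost commuting matrices \cite{EL,HL}. The plan of prescribing the operators on a space and then applying $K$-theory goes back to Gowers and Maurey~\cite{GM}. We work in dimension four because the first Chern number cancels when a complex projection is regarded as a real one, while the second doubles.

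\subsection*{Outline of the proof}

\subsubsection*{1) The space.}
A \emph{stage} is a polytope of weights on a box, generated by sparse random sets. The norm of $L$ is built from one stage in Theorem~\ref{thm:finite}, and from infinitely many in Theorem~\ref{thm:infinite}. The projection $P$ is a fixed convolution operator.

\subsubsection*{2) Discretization and powering.}
With positive probability, every family of long-range test vectors is sampled faithfully by one of the random sets (Lemma~\ref{lem:sampling}). This bounds the long-range entries of all operators (Proposition~\ref{prop:far}).

\subsubsection*{3) Crossings.}
For every bounded projection, each large rectangle in a fixed coordinate plane is crossed by a path along which the local index is defined (Proposition~\ref{prop:cross}).

\subsubsection*{4) Conclusion.}
Horizontal and vertical crossings meet. Hence consecutive partial sum projections of a good basis have the same index. This is absurd, since $0$ and $P$ have different indices. In infinite dimensions, crossings carry the index of a projection from the origin to infinity, where a finite rank projection has index zero.

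\subsection*{Parameter guide}
\begin{center}
\fbox{\begin{minipage}{0.93\linewidth}\small
\begin{tabular}{@{}p{0.27\linewidth}p{0.69\linewidth}@{}}
$R$, $\Omega=2^R$ & cutoff between short and long range; oscillation of the weights.\\
$\theta$, $M=\Omega^\theta$ & exponent of the weights; resulting distortion of the Euclidean norm.\\
$N$, $Q$, $m=|Q|^3$ & side of the box, its index set, and the number of random sets.\\
$\delta=1/(8\Omega^8)$, $b=\Omega^{11}$ & density of a random set; size of a test set.\\
$K\le M^{1/40}$ & bound on the projections to be excluded.\\
$\ell_-=C_1K^2R^9$, $\ell_+=M^{1/16}$ & range of scales at which the index is computed.
\end{tabular}
\end{minipage}}
\end{center}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} defines $L$ and $P$. Section~\ref{sec:random} contains the probabilistic argument, and Section~\ref{sec:index} the local index. The theorems are proved in Section~\ref{sec:completion}. The appendices treat a standard lattice inequality, the index of $P$, and the choice of parameters.

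The letters $c,C$ denote positive absolute constants. The absolute constant $R_0$ below is taken as large as the estimates require.

\section{Preliminaries}\label{sec:prelim}

\subsection{The grid and the stages}

Let $V$ be $\Z^4$ or a torus $\Z_T^4$, and put $I=V\times\{1,\dots,8\}$. An index $y\in I$ has a \emph{site} in $V$ and a \emph{label}. We write $|y-z|$ for the $\ell_\infty$-distance between sites, so a ball of radius $r\ge1$ contains at most $Cr^4$ indices. When $V$ is a torus, we allow $I$ to contain finitely many further \emph{isolated} indices, each at infinite distance from all the others.

A \emph{stage} has three parameters: an integer $R\ge R_0$, a number $0<\theta\le1/4$, and a power of two $N$ with
\begin{equation}\label{eq:N}
\Omega^{13}\le N\le2^{\sqrt\Omega},\qquad\text{where }\Omega:=2^R.
\end{equation}
On a torus we require $T\ge2N$. Let $Q$ be the set of indices with site in $[-N/2,N/2)^4$, and put
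$$
M:=\Omega^\theta,\qquad b:=\Omega^{11},\qquad \delta:=1/(8\Omega^8),\qquad m:=|Q|^3.
$$
Divide $Q$ into \emph{cells}, each consisting of the $1/\delta$ indices above a cube of side $\Omega^2$. A \emph{transversal} is a subset of $Q$ with exactly one index in each cell.

The stage also comes with transversals $A_1,\dots,A_m$, which will always be chosen as in Lemma~\ref{lem:sampling}. In particular they cover $Q$. They define the weights
$$
W_i(y):=2^{-\min\{R,\ \dist(y,\,A_i\cup(I\setminus Q))\}},\qquad
\cW:=\conv\{W_1,\dots,W_m\}.
$$
Every $W\in\cW$ satisfies
\begin{equation}\label{eq:W}
\Omega^{-1}\le W\le1,\qquad W=1\text{ off }Q,\qquad W(y)\le2^{|y-z|}W(z).
\end{equation}
For every $y\in I$ there is $W\in\cW$ with $W(y)=1$.

\subsection{The lattice}

Take a finite or infinite sequence of stages on $I$, indexed by $j$, with $\Theta:=\sum_j\theta_j\le1/4$. Let $L$ be the completion of the finitely supported vectors under
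\begin{equation}\label{eq:norm}
\|x\|^2:=\sup_{W^{(j)}\in\cW_j}\ \sum_{y\in I}|x_y|^2\prod_jW^{(j)}(y)^{2\theta_j}.
\end{equation}
The unit vectors $e_y$ form a normalized $1$-unconditional basis, and $\|x\|\le\|x\|_2$. An operator $S$ on $L$ has matrix entries $S_{yz}=(Se_z)_y$, with $|S_{yz}|\le\|S\|$.

For a nonempty set $J$ of stages, put $\theta_J=\sum_{j\in J}\theta_j$. Let $\cU_J$ be the pointwise closure of the set of functions $U$ such that
$$
0\le U\le\prod_{j\in J}(W^{(j)})^{\theta_j/\theta_J}\qquad\text{for some }W^{(j)}\in\cW_j.
$$
Geometric means are concave, so $\cU_J$ is convex. It is compact, and for each $y$ it contains a function with $U(y)=1$. In \eqref{eq:norm} the factors with $j\in J$ can be replaced by a single factor $U^{2\theta_J}$, $U\in\cU_J$.

The following lemma is proved in Appendix~\ref{app:standard}.

\begin{lemma}\label{lem:square}
The space $L$ is uniformly convex. For every operator $S$ on $L$ and all $x_1,\dots,x_r\in L$,
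$$
\Bigl\|\Bigl(\sum_i|Sx_i|^2\Bigr)^{1/2}\Bigr\|\le2\|S\|\,\Bigl\|\Bigl(\sum_i|x_i|^2\Bigr)^{1/2}\Bigr\|.
$$
\end{lemma}

\subsection{The projection}\label{sec:P}

Fix a Lipschitz map $\beta$ from $\R^4$ to the rank two orthogonal projections of $\C^4$ with two properties. It equals a constant $\beta_\infty$ outside $(-1,1)^4$, and $[\beta]-[\beta_\infty]$ generates $\widetilde K^0(S^4)$. Such a map comes from the quaternionic Hopf bundle. Define $\beta^\circ$ on $\T^4=\R^4/\Z^4$ by $\beta^\circ(x)=\beta(4x)$ for $x\in[-\frac12,\frac12]^4$. Its Chern character is $2+\omega$, where $\omega$ generates $H^4(\T^4;\Z)$.

Approximate $\beta^\circ$ uniformly by a Hermitian trigonometric polynomial and take the spectral projection for $(\frac12,\infty)$. This gives a real-analytic projection-valued function $p_0$ with the same Chern character. Convolution with its Fourier coefficients, periodized if $V$ is a torus, is an orthogonal projection on $\ell_2(V;\C^4)$.

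Let $P$ be this projection regarded as a real operator on $\ell_2(V;\R^8)$. For complex scalars we complexify it. On isolated indices $P$ acts as the identity.

The kernel of $P$ on $\Z^4$ satisfies $\|\widehat p(u)\|\le Ce^{-c|u|}$. On $\Z_T^4$ without isolated indices, $P$ has rank $4T^4$. The complexified symbol $p(\xi)$ is unitarily equivalent to $p_0(\xi)\oplus\overline{p_0(-\xi)}$. Both complex conjugation of a bundle and the map $\xi\mapsto-\xi$ preserve the degree four part of the Chern character. Hence
\begin{equation}\label{eq:ch}
\ch(p)=4+2\omega.
\end{equation}

\begin{lemma}\label{lem:Pnorm}
If $\Theta\le c$, then $P$ is a projection on $L$ of norm at most $1+C\Theta$.
\end{lemma}

\begin{proof}
Let $w=\prod_j(W^{(j)})^{\theta_j}$ be a weight in \eqref{eq:norm} which is not identically zero. By \eqref{eq:W} it is positive and $|w(y)/w(z)-1|\le2^{\Theta|y-z|}-1$. Therefore
$$
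\|wPw^{-1}-P\|_{\ell_2\to\ell_2}\le\sum_{u\in\Z^4}\|\widehat p(u)\|\,(2^{\Theta|u|}-1)\le C\Theta .
$$
So $\|wPx\|_2\le(1+C\Theta)\|wx\|_2$. Take the supremum over $w$.
\end{proof}

\section{Random weights and long-range entries}\label{sec:random}

\subsection{Discretization and powering}

Fix the parameters of one stage. A \emph{test} is a triple $(Z,f,h)$ in which
\begin{itemize}
\item $Z\subset Q$ and $|Z|=b$;
\item $f:Z\to[0,\infty)$ and $\sum_{y\in Z}f(y)\le b$;
\item $h:Z\times Q\to[0,\infty)$ vanishes when $|y-w|\le R$, and $\sum_wh(y,w)\le\Omega^2$ for each $y\in Z$.
\end{itemize}
We write $h_j(y):=\sum_{w\in Q}h(y,w)W_j(w)$ for $j\le m$.

\begin{lemma}[Uniform sampling]\label{lem:sampling}
Let $A_1,\dots,A_m$ be independent uniformly distributed transversals. With probability at least $1/2$ they cover $Q$ and have the following property. For every test such that
\begin{equation}\label{eq:hyp}
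\sum_{y\in Z}h_j(y)\le b\qquad\text{for all }j\le m,
\end{equation}
there is $i\le m$ for which $E:=A_i\cap Z$ is nonempty and
\begin{equation}\label{eq:concl}
\sum_{y\in E}\bigl(f(y)+h_j(y)\bigr)\le32|E|\qquad\text{for all }j\le m.
\end{equation}
\end{lemma}

\begin{proof}
The sets fail to cover $Q$ with probability at most $|Q|(1-\delta)^m$, which is negligible.

\subsubsection*{Step 1: a net of tests.}
Round $f$ down to integers and $h$ down to multiples of $1/|Q|$. The result is a test, \eqref{eq:hyp} is preserved, and each $f(y)+h_j(y)$ decreases by at most $2$. So it suffices to treat rounded tests, with $30$ in place of $32$. There are at most $\exp(C|Q|^2\log|Q|)$ of them.

Put $W_\emptyset(w)=2^{-\min\{R,\dist(w,I\setminus Q)\}}$. This weight is not random and is dominated by every $W_j$. Hence \eqref{eq:hyp} can only hold if
\begin{equation}\label{eq:empty}
\sum_{y,w}h(y,w)W_\emptyset(w)\le b.
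\end{equation}
Fix a rounded test satisfying \eqref{eq:empty}.

\subsubsection*{Step 2: a set against its own weight.}
Call $i$ \emph{regular} if
$$
|A_i\cap Z|\ge\delta b/2\qquad\text{and}\qquad\sum_{y\in A_i\cap Z}\bigl(f(y)+h_i(y)\bigr)\le12\delta b.
$$
The variable $|A_i\cap Z|$ is a sum of independent indicators, one for each cell, and has mean $\delta b=\Omega^3/8$. By Chebyshev's inequality the first condition fails with probability at most $1/4$.

Let $|y-w|>R$ and condition on $y\in A_i$. Every other index then lies in $A_i$ with probability at most $\delta$. So $A_i$ comes within distance $R$ of $w$ with probability at most $CR^4\delta\le\Omega^{-1}\le W_\emptyset(w)$. If it does not, then $W_i(w)=W_\emptyset(w)$. Thus
$$
\EE\bigl[W_i(w)\mid y\in A_i\bigr]\le2W_\emptyset(w).
$$
By \eqref{eq:empty}, the sum in the second condition has mean at most $3\delta b$. That condition therefore also fails with probability at most $1/4$.

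The indices $i$ are thus regular independently, each with probability at least $1/2$. By Hoeffding's inequality, at least $m/4$ of them are regular, except with probability $e^{-m/8}$.

\subsubsection*{Step 3: a set against another weight.}
Say that $j\ne i$ \emph{obstructs} $i$ if
$$
\sum_{y\in Z}h_j(y)\le b\qquad\text{and}\qquad\xi:=\sum_{y\in A_i\cap Z}h_j(y)>3\delta b.
$$
Fix any value of $A_j$ for which the first inequality holds. Then $\xi$ is a sum over cells of independent variables with values in $[0,\Omega^2]$, and $\EE\xi\le\delta b$. Hence $\EE e^{\xi/\Omega^2}\le\exp((e-1)\delta b/\Omega^2)$. For every value of $A_j$ we obtain
\begin{equation}\label{eq:obstruct}
\PP\{j\text{ obstructs }i\mid A_j\}\le e^{-\delta b/\Omega^2}=e^{-\Omega/8}\le m^{-3}.
\end{equation}
The last step uses $\log m\le C\sqrt\Omega$, which follows from \eqref{eq:N}.

\subsubsection*{Step 4: powering.}
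Suppose that at least $m/4$ indices are obstructed, and choose an obstructing index $j(i)$ for each of them. The graph with edges $\{i,j(i)\}$ has at most one cycle in each component, so it is $3$-colourable. Hence there is a set $J$ of $r=\lceil m/12\rceil$ obstructed indices with $j(J)\cap J=\emptyset$.

There are at most $m^{2r}$ choices of $J$ and of the map $j(\cdot)$ on $J$. For each choice, condition on $(A_j)_{j\notin J}$. The $r$ obstructions become independent, and \eqref{eq:obstruct} bounds their joint probability by $m^{-3r}$.

Thus, except with probability $e^{-m/8}+m^{-m/12}$, some regular index $i$ is unobstructed. If \eqref{eq:hyp} holds, then for this $i$ and every $j$ the left side of \eqref{eq:concl} is at most $15\delta b\le30|E|$. Since $m=|Q|^3$, a union bound over the net finishes the proof.
\end{proof}

\subsection{The long-range estimate}\label{sec:far}

Single out the $k$th stage of $L$ and drop the subscript $k$ from its parameters. Put
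$$
\mu:=\prod_{j<k}M_j,\qquad\vartheta:=\sum_{j>k}\theta_j,
$$
and assume that the other stages interfere little, in the sense that
\begin{equation}\label{eq:sep}
\mu\le M^{1/4},\qquad b^{\vartheta}\le2.
\end{equation}
Let $\cU=\cU_{\{j>k\}}$. For a function $G\ge0$ on $I$ define
$$
[G]:=\sup_{W\in\cW,\ U\in\cU}\ \sum_wG(w)W(w)^{2\theta}U(w)^{2\vartheta}.
$$
If $k$ is the last stage, $U$ is omitted here and in what follows. By \eqref{eq:W},
\begin{equation}\label{eq:compare}
\|x\|^2\le[\,|x|^2\,]\le\mu^2\|x\|^2.
\end{equation}

Given at most $b$ indices, an average of at most $b$ members of $\cU$ is at least $1/b$ at each of them. There $U^{2\vartheta}\ge1/4$. So if $G$ is supported on at most $b$ indices, then
\begin{equation}\label{eq:lower}
[G]\ge\frac1{4M^2}\sum_wG(w),\qquad\text{and}\qquad[G]\ge\frac14\sum_wG(w)\ \text{ if the support lies in one }A_i.
\end{equation}

Call a set $Z'$ of $b$ indices \emph{thin} if, for every $i$, at most $b/\Omega$ of its points satisfy $W_i(y)>\Omega^{-1}$. Since $\Omega W\ge1$, we have $W^{2\theta}=M^{-2}(\Omega W)^{2\theta}\le M^{-2}\Omega W$. The right side is linear in $W$, so
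\begin{equation}\label{eq:thin}
[1_{Z'}]\le M^{-2}\max_i\sum_{y\in Z'}\Omega W_i(y)\le2b/M^2\qquad\text{for thin }Z'.
\end{equation}

\begin{proposition}[Long-range entries]\label{prop:far}
Assume \eqref{eq:sep}. Let $S,S'$ be operators on $L$ of norm at most $K$. Let $Z\subset Q$ have $b$ elements, and let $\sigma:Z\to I$ be injective with thin image. Then some $y\in Z$ satisfies
$$
\sum_{w:\,|w-y|>R}|S_{yw}|\,|S'_{w,\sigma(y)}|\le\frac{C\mu^2K^2}{M}.
$$
\end{proposition}

\begin{proof}
It suffices to prove this with $w$ restricted to an arbitrary finite set. Denote the restricted sum by $t_y$. Choose finitely supported vectors $g_y$, vanishing within distance $R$ of $y$, with
$$
|g_y|\le|S'e_{\sigma(y)}|,\qquad(Sg_y)_y=t_y.
$$
Put $G=\sum_{y\in Z}|g_y|^2$ and $\Lambda=3\mu K/M$. Lemma~\ref{lem:square}, \eqref{eq:compare} and \eqref{eq:thin} give
\begin{equation}\label{eq:G}
[G]\le4\mu^2K^2[1_{\sigma(Z)}]\le\Lambda^2b,\qquad[\,|g_y|^2\,]\le\mu^2K^2\le\Lambda^2M^2.
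\end{equation}

\subsubsection*{Step 1: linearization at an optimal weight.}
Let $(W_*,U_*)$ attain the supremum defining $[G]$. Then $U_*>0$ on the support of $G$. Indeed, if $U_*(w)=0$ there, moving a fraction $t$ of the way towards some $U$ with $U(w)=1$ gains a multiple of $t^{2\vartheta}$ and loses only $O(t)$.

All sums over $w$ below run over the support of $G$. Set
$$
a(y,w):=\Lambda^{-2}|g_y(w)|^2W_*(w)^{2\theta}U_*(w)^{2\vartheta}.
$$
By \eqref{eq:G}, the total sum of $a$ is at most $b$, and its row sums are at most $M^2$. Differentiating at the maximum along segments in $\cW$ and in $\cU$ gives
\begin{equation}\label{eq:first}
\sum_{y,w}a(y,w)\frac{W(w)}{W_*(w)}\le b,\qquad
\sum_{y,w}a(y,w)\frac{U(w)}{U_*(w)}\le b\qquad(W\in\cW,\ U\in\cU).
\end{equation}
Since $4\theta\le1$, the arithmetic-geometric mean inequality also gives
\begin{equation}\label{eq:amgm}
(W/W_*)^{2\theta}(U/U_*)^{2\vartheta}\le1+W/W_*+(U/U_*)^{4\vartheta}.
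\end{equation}

\subsubsection*{Step 2: the later stages.}
Define
$$
F(y):=\max_{U\in\cU}\sum_wa(y,w)\Bigl(2+\bigl(U(w)/U_*(w)\bigr)^{4\vartheta}\Bigr).
$$
Let $\bar U\in\cU$ be the average of the $b$ maximizers. Each of them is at most $b\bar U$. Using $b^{4\vartheta}\le16$, the inequality $t^{4\vartheta}\le1+t$, and \eqref{eq:first}, we get
$$
\sum_{y\in Z}F(y)\le2b+16\sum_{y,w}a(y,w)\Bigl(1+\frac{\bar U(w)}{U_*(w)}\Bigr)\le34b.
$$

\subsubsection*{Step 3: sampling.}
Put $f=F/34$, and $h(y,w)=a(y,w)/W_*(w)$ for $w\in Q$. The row sums of $h$ are at most $\Omega M^2\le\Omega^2$. So $(Z,f,h)$ is a test, and \eqref{eq:first} gives \eqref{eq:hyp}. Let $E=A_i\cap Z$ be the set supplied by Lemma~\ref{lem:sampling}. Off $Q$ we have $W/W_*=1$. Therefore \eqref{eq:amgm} and \eqref{eq:concl} yield
$$
\Bigl[\sum_{y\in E}|g_y|^2\Bigr]\le\Lambda^2\max_{j\le m}\sum_{y\in E}\bigl(F(y)+h_j(y)\bigr)\le C\Lambda^2|E|.
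$$
The function $\sum_{y\in E}|Sg_y|^2$ is at least $t_y^2$ at each $y\in E$, and $E\subset A_i$. By \eqref{eq:lower}, \eqref{eq:compare} and Lemma~\ref{lem:square},
$$
\frac14\sum_{y\in E}t_y^2\le\Bigl[\sum_{y\in E}|Sg_y|^2\Bigr]\le4\mu^2K^2\Bigl[\sum_{y\in E}|g_y|^2\Bigr]\le C\mu^2K^2\Lambda^2|E|.
$$
Hence $t_y\le C\mu K\Lambda$ for some $y\in E$.
\end{proof}

\section{The local index}\label{sec:index}

\subsection{Definition and invariance}

Fix a centre $v\in\R^4$ and a real scale $\ell\ge1$, with $\ell\le T/4$ on a torus. Let $B=\{y\in I:|y-v|<\ell\}$. For $y\in B$ put
$$
D_y:=\beta\bigl((y-v)/\ell\bigr)-\beta_\infty\in M_4(\C),
$$
and put $D_y=0$ otherwise. Then $\|D_y\|\le1$ and $\|D_y-D_z\|\le\min\{1,C|y-z|/\ell\}$.

For a matrix $S$ indexed by $I$, let $S_B$ be its compression to $B$. On $\C^B\otimes\C^4$ consider
$$
\Phi:=\beta_\infty+S_BD,\qquad D=\bigoplus_{y\in B}D_y,
$$
where $S_B$ acts on the first factor and $\beta_\infty$ on the second. Each $\beta_\infty+D_y$ is a projection, so $\beta_\infty D+D\beta_\infty=D-D^2$. Consequently
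\begin{equation}\label{eq:defect}
\Phi^2-\Phi=(S_BDS_B-S_BD)D.
\end{equation}

\begin{definition}[Local index]
The triple $(v,\ell,S)$ is \emph{admissible} if $\Phi$ has no eigenvalue with real part $1/2$. In that case, counting algebraic multiplicities,
$$
\ind_{v,\ell}(S):=\#\{\text{eigenvalues of $\Phi$ with real part}>1/2\}-2|B|.
$$
\end{definition}

We record three immediate properties.

First, $\ind_{v,\ell}(0)=0$.

Second, $|z^2-z|\ge1/4$ when $\operatorname{Re}z=1/2$. So the triple is admissible whenever \eqref{eq:defect} is smaller than $1/4$ in some operator norm.

Third, replacing $B$ by a larger finite set makes $\Phi$ block triangular, with one new diagonal block $\beta_\infty$ for each new index. This changes neither admissibility nor the index. We may thus keep $B$ fixed while varying $v$ and $\ell$ slightly. It follows that admissibility is an open condition on $v$, $\ell$ and finitely many entries of $S$, and that \emph{the index is locally constant on admissible triples}.

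\begin{lemma}\label{lem:indexP}
There are an absolute constant $\ell_0$ and an integer $\iota\ne0$ such that $(v,\ell,P)$ is admissible with index $\iota$ whenever $\ell\ge\ell_0$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:index}.
\end{proof}

\subsection{Good centres and crossings}

Return to the $k$th stage, as in Section~\ref{sec:far}. In addition to \eqref{eq:sep}, assume
\begin{equation}\label{eq:K}
R^{1000}\le M,\qquad1\le K\le M^{1/40}.
\end{equation}
In particular $M$ is large. With a sufficiently large absolute constant $C_1$, set
$$
\ell_-:=C_1K^2R^9,\qquad\ell_+:=M^{1/16},\qquad\eta:=M^{-1/3}.
$$
Then $\ell_-\le C_1M^{0.059}\le\ell_+$.

Let $S$ be a projection on $L$ with $\|S\|\le K$. Let $\Delta$ be an operator on $L$ with $\|\Delta\|\le2K$ and $\rank\Delta\le M$. An index $y\in Q$ is \emph{bad} if some $z$ with $|z-y|\le3\ell_+$ satisfies one of the following:
\begin{enumerate}
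\item[(a)] $\sum_{w:\,|w-y|>R}|S_{yw}||S_{wz}|>\eta$;
\item[(b)] $|z-y|>R$ and $|S_{yz}|>\eta$;
\item[(c)] $|\Delta_{yz}|>\eta$.
\end{enumerate}
Let $\Sigma$ be the set of integer points of the square $[-N/4,N/4]^2\times\{0\}^2$. A point $v\in\Sigma$ is \emph{good} for $(S,\Delta)$ if no bad index lies within distance $2\ell_+$ of it. A \emph{good crossing} of a rectangle in $\Sigma$ is a nearest-neighbour path of good points of the rectangle which joins two opposite sides.

\begin{proposition}[Crossings]\label{prop:cross}
Assume \eqref{eq:sep} and \eqref{eq:K}.
\begin{enumerate}
\item[(i)] If $v_0$ is good, $|v-v_0|\le1$, $\ell\in[\ell_-,\ell_+]$ and $t\in[0,1]$, then $(v,\ell,S+t\Delta)$ is admissible.
\item[(ii)] Every rectangle in $\Sigma$ with both sides at least $\Omega^{12}$ has a horizontal and a vertical good crossing.
\end{enumerate}
In particular, $\ind_{v,\ell}(S+t\Delta)$ is constant as $v$ ranges over a connected set of good points, $\ell$ over $[\ell_-,\ell_+]$, and $t$ over $[0,1]$.
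\end{proposition}

\begin{proof}
(i) We use the operator norm on $\ell_\infty(B;\ell_2^4)$, which is bounded by the largest row sum of the norms of the $4\times4$ blocks. No index within distance $R$ of $B$ is bad. Also $|B|\eta\le CM^{-1/12}$.

Since $S^2=S$ and $D_w=0$ off $B$, the $(y,z)$ block of $S_BDS_B-S_BD$ equals
$$
\sum_{w\in I}S_{yw}S_{wz}(D_w-D_z).
$$
Fix $y\in B$, sum the norms over $z\in B$, and divide the terms into three groups.
\begin{itemize}
\item Those with $|w-y|>R$ contribute at most $|B|\eta$, because (a) fails at $y$.
\item Those with $|w-y|\le R<|w-z|$ contribute at most $CR^4K|B|\eta$, because (b) fails at $w$.
\item Those with $|w-y|\le R$ and $|w-z|\le R$ contribute at most $CR^8K^2\cdot R/\ell$, by the Lipschitz bound on $D$.
\end{itemize}
The failure of (b) and (c) also gives $\|S_B\|\le CKR^4$ and $\|\Delta_B\|\le|B|\eta$. So replacing $S$ by $S+t\Delta$ changes \eqref{eq:defect} by at most $CKR^4|B|\eta$. Altogether,
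$$
\|\Phi^2-\Phi\|\le\frac{CK^2R^9}{\ell}+CKR^4M^{-1/12}.
$$
The first term is at most $C/C_1$. In the second, $KR^4\le M^{0.029}$. The total is therefore less than $1/4$.

(ii) Suppose that a good crossing in one direction does not exist. By planar duality (the Hex lemma for the square grid), the rectangle is crossed in the other direction by a self-avoiding path of points that are not good, with diagonal steps allowed. This path has at least $\Omega^{12}$ vertices. Let $\gamma$ consist of the first $r=\lceil C_2\ell_+^6b\rceil\le\Omega^{12}$ of them, where $C_2$ is a large absolute constant.

A bad index lies within distance $2\ell_+$ of at most $C\ell_+^2$ vertices of $\gamma$. So at least $r/(C\ell_+^2)$ bad indices lie within that distance of $\gamma$. Choose a witness $z=\sigma(y)$ for each such index $y$. Classify these indices by the condition (a), (b) or (c) that holds, by the labels of $y$ and $z$, and by the difference of their sites. There are at most $C\ell_+^4$ classes. Hence one class contains a set $Z$ of $b$ indices, and $\sigma$ is injective on $Z$.

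The set $\sigma(Z)$ is thin. Indeed, it lies within distance $5\ell_+$ of $\gamma$, and so at distance more than $R$ from $I\setminus Q$. Cutting $\gamma$ into pieces of length $\Omega^2$ shows that its $(5\ell_++R)$-neighbourhood meets at most $Cr/\Omega^2$ cells. Each cell contains one point of $A_i$. So the number of points of $\sigma(Z)$ at which $W_i>\Omega^{-1}$ is at most
$$
CR^4r/\Omega^2\le CR^4\ell_+^6\,b/\Omega^2\le b/\Omega.
$$

If the class is of type (a), apply Proposition~\ref{prop:far} with $S'=S$. If it is of type (b), apply it with $S'$ the identity. In both cases we obtain $\eta<C\mu^2K^2/M\le CM^{-9/20}$, which is false.

If the class is of type (c), consider the submatrix of $\Delta$ with rows $Z$ and columns $\sigma(Z)$. For $x$ supported on $\sigma(Z)$, \eqref{eq:lower} and \eqref{eq:compare} give
$$
\|1_Z\Delta x\|_2\le2M\mu\|\Delta x\|\le4M\mu K\|x\|_2.
$$
The submatrix has rank at most $M$. Its squared Hilbert--Schmidt norm is thus at most $16M^3\mu^2K^2\le M^4\le\Omega$. But it is also at least $b\eta^2\ge\Omega^{10}$, a contradiction.

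The last assertion follows from (i) and the local constancy of the index.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

We use repeatedly that a horizontal and a vertical nearest-neighbour crossing of the same square have a common vertex.

\subsection{Proof of Theorem~\ref{thm:finite}}

Take $\theta=c\varepsilon$, with $c$ so small that Lemma~\ref{lem:Pnorm} gives $\|P\|\le1+\varepsilon$. Let $T$ be the largest integer with $4T^4\le n$. Use $V=\Z_T^4$, together with $n-4T^4$ isolated indices. Then $\rank P=n$ and $|I|\le2n$.

Let $R$ be the largest integer with $2^{13R+1}\le T$. Build $L$ from a single stage with parameters $R$, $\theta$ and $N=\Omega^{13}$. Here $\mu=1$ and $\vartheta=0$, so \eqref{eq:sep} holds. Moreover $\Omega\ge cn^{1/52}$. Put $K=M^{1/40}$. For $n\ge n_0(\varepsilon)$ we have $R\ge R_0$, $\ell_+\ge\ell_0$, and \eqref{eq:K}.

Suppose that $PL$ has a basis with partial sum projections $\Pi_0=0,\Pi_1,\dots,\Pi_n$, all of norm at most $K/2$. The operators $S_j=\Pi_jP$ are projections on $L$ of norm at most $K$. The differences $\Delta_j=S_{j+1}-S_j$ have rank one and norm at most $2K$.

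For $0\le j<n$, Proposition~\ref{prop:cross} gives a horizontal crossing $H_j$ and a vertical crossing $H_j'$ of $\Sigma$, both good for $(S_j,\Delta_j)$. Their union is connected. So there is an integer $\iota_j$ with
$$
\ind_{v,\ell_+}(S_j)=\ind_{v,\ell_+}(S_{j+1})=\iota_j\qquad(v\in H_j\cup H_j').
$$
Evaluating the index of $S_{j+1}$ at a point of $H_j\cap H_{j+1}'$ gives $\iota_j=\iota_{j+1}$. However, $\iota_0=0$ because $S_0=0$, while $\iota_{n-1}=\iota\ne0$ because $S_n=P$. This contradiction shows that
$$
\bc(PL)\ge\tfrac12M^{1/40}\ge n^{\theta/2100}
$$
for all large $n$. \qed

\subsection{Proof of Theorem~\ref{thm:infinite}}

Let $V=\Z^4$. For a large integer $R_1$ define
\begin{equation}\label{eq:params}
R_{k+1}:=22\cdot5^{k+1}R_k,\qquad\theta_k:=5^k/R_k,\qquad N_k:=\Omega_{k+1}^{13}\qquad(k\ge1).
\end{equation}

\begin{lemma}[Parameter constraints]\label{lem:params}
If $R_1$ is large enough, then \eqref{eq:params} defines a sequence of stages with $\Theta\le6/R_1$, and each of them satisfies \eqref{eq:sep}. For every $K\ge1$ there is $k_0\ge2$ such that each stage $k\ge k_0$ satisfies \eqref{eq:K} and
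\begin{equation}\label{eq:overlap}
\max\{\ell_0,\ell_-^{(k+1)}\}\le\ell_+^{(k)}\le\ell_+^{(k+1)}.
\end{equation}
\end{lemma}

The verification is in Appendix~\ref{app:params}. Build $L$ from these stages. By Lemmas~\ref{lem:square} and~\ref{lem:Pnorm}, $L$ is uniformly convex, and $\|P\|\le1+\varepsilon$ if $R_1$ is large.

Suppose that finite rank projections $\Pi_j$ on $PL$ converge pointwise to the identity. By uniform boundedness, the projections $\Pi_jP$ on $L$ have norm at most some $K\ge1$. Take $k_0$ from Lemma~\ref{lem:params}, and write $\Sigma_k$ for the square of stage $k$.

\subsubsection*{Step 1: the index near the origin.}
The matrices $\Pi_jP$ converge entrywise to $P$, and $\Sigma_{k_0}$ is finite. By Lemma~\ref{lem:indexP} and local constancy, we can fix one projection $S=\Pi_jP$ such that
\begin{equation}\label{eq:start}
\ind_{v,\ell_+^{(k_0)}}(S)=\iota\qquad\text{for all }v\in\Sigma_{k_0}.
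\end{equation}

\subsubsection*{Step 2: a cross at each stage.}
For $k\ge k_0$ let $\Delta_k=-S$ if $\rank S\le M_k$, and $\Delta_k=0$ otherwise. The rectangle
$$
[-N_k/4,N_k/4]\times[-N_{k-1}/4,N_{k-1}/4]
$$
lies in $\Sigma_k$, and its short side is $\Omega_k^{13}/2\ge\Omega_k^{12}$. Apply Proposition~\ref{prop:cross} at stage $k$ to $(S,\Delta_k)$. It gives a horizontal good crossing $H_k$ of this rectangle, and a vertical good crossing $H_k'$ of the transposed rectangle.

Both paths cross $\Sigma_k$, so they meet. Hence there is an integer $\iota_k$ with
$$
\ind_{v,\ell}(S)=\ind_{v,\ell}(S+\Delta_k)=\iota_k
\qquad\bigl(v\in H_k\cup H_k',\ \ell\in[\ell_-^{(k)},\ell_+^{(k)}]\bigr).
$$

\subsubsection*{Step 3: passing to the next stage.}
The path $H_{k+1}$ stays in the strip $|v_2|\le N_k/4$. It therefore contains a horizontal crossing of $\Sigma_k$, and so it meets $H_k'$ at some point $v$. By \eqref{eq:overlap}, the scale $\ell_+^{(k)}$ is allowed at both stages. Thus
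$$
\iota_k=\ind_{v,\ell_+^{(k)}}(S)=\iota_{k+1}.
$$
By \eqref{eq:start}, $\iota_k=\iota\ne0$ for every $k\ge k_0$. But $S$ has finite rank, so $\Delta_k=-S$ for large $k$, and then $\iota_k$ is the index of $0$. This contradiction proves the theorem. \qed

\appendix

\section{A standard lattice inequality}\label{app:standard}

Lemma~\ref{lem:square} is an instance of inequalities of Maurey and Krivine; see \cite[Sections 1.d and 1.f]{LT2}. We give a direct proof.

\begin{proof}[Proof of Lemma~\ref{lem:square}]
Write $\|x\|^2=\sup_{U\in\cU}\sum_y|x_y|^2U(y)^{2\Theta}$, where $\cU=\cU_J$ and $J$ is the set of all stages. This formula shows that $L$ is $2$-convex:
$$
\Bigl\|\Bigl(\sum_i|x_i|^2\Bigr)^{1/2}\Bigr\|^2\le\sum_i\|x_i\|^2.
$$
Let $q=2/(1-2\Theta)\in(2,4]$. For $U_i\in\cU$ and a probability vector $(\alpha_i)$, H\"older's inequality gives, pointwise,
$$
\sum_i|x_i|^2(\alpha_iU_i)^{2\Theta}\le\Bigl(\sum_i|x_i|^q\Bigr)^{2/q}\Bigl(\sum_i\alpha_iU_i\Bigr)^{2\Theta}.
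$$
Sum over $y$ and use the convexity of $\cU$. Then optimize over the $U_i$, and take $\alpha_i$ proportional to $\|x_i\|^q$. The result is $q$-concavity:
$$
\sum_i\|x_i\|^q\le\Bigl\|\Bigl(\sum_i|x_i|^q\Bigr)^{1/q}\Bigr\|^q.
$$
For independent random signs $\epsilon_i$, these two inequalities yield
\begin{align*}
\Bigl\|\Bigl(\sum|Sx_i|^2\Bigr)^{1/2}\Bigr\|
&\le\|S\|\Bigl(\EE\Bigl\|\sum\epsilon_ix_i\Bigr\|^q\Bigr)^{1/q}\\
&\le\|S\|\,\Bigl\|\Bigl(\EE\Bigl|\sum\epsilon_ix_i\Bigr|^q\Bigr)^{1/q}\Bigr\|
\le3^{1/4}\|S\|\,\Bigl\|\Bigl(\sum|x_i|^2\Bigr)^{1/2}\Bigr\|.
\end{align*}
The last step is the fourth moment bound for random signs. For unit vectors $x,x'$ the same two inequalities give
$$
\|x+x'\|^q+\|x-x'\|^q\le\bigl\|(2|x|^2+2|x'|^2)^{1/2}\bigr\|^q\le2^q,
$$
which implies uniform convexity.
\end{proof}

\section{The index of the projection}\label{app:index}

This is a discrete form of the index theorem for a twisted Dirac operator on $\T^4$. We derive it from an explicit computation in one variable; compare~\cite{EL}. We use only that $K^0(\T^8)$ is torsion free, so that the Chern character is injective on it.

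\begin{proof}[Proof of Lemma~\ref{lem:indexP}]
The proof has four steps.

\subsubsection*{Step 1: the index is constant at large scales.}
Since $\beta$ is Lipschitz and $\sum_u|u|\,\|\widehat p(u)\|<\infty$, the commutator $DP-PD$ has $\ell_2$ operator norm at most $C/\ell$. The matrix $P_BDP_B-P_BD$ is a compression of $P(DP-PD)$. By \eqref{eq:defect}, $\|\Phi^2-\Phi\|\le C/\ell$.

The compressions $P_B$ obtained from $\Z^4$ and from a torus with $T\ge4\ell$ differ in norm by at most $Ce^{-c\ell}$. The same bound on $\Phi^2-\Phi$ therefore holds on the segment between them. So for $\ell\ge\ell_0$ all these triples are admissible and have a common index $\iota$. We compute it with $v=0$, $V=\Z_T^4$, $T=4\ell$ and $\ell\to\infty$ through the integers. We enlarge $B$ to the whole of $V\times\{1,\dots,8\}$.

\subsubsection*{Step 2: a homomorphism on $K$-theory.}
On $\ell_2(\Z_T^4)$ consider the four coordinate shifts and the four operators of multiplication by $e^{2\pi\mathrm iy_a/T}$. Their commutators have norm $O(1/T)$. They therefore define a $*$-homomorphism
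$$
\pi:C(\T^4_\xi\times\T^4_x)\longrightarrow\prod_TM_{T^4}(\C)\Big/\bigoplus_TM_{T^4}(\C),
$$
which sends $e^{2\pi\mathrm i\xi_a}$ to the shifts and $e^{2\pi\mathrm ix_a}$ to the multipliers.

A projection in a matrix algebra over the quotient lifts to a sequence of projections. For large $T$ their ranks depend only on its Murray--von Neumann class. This gives an additive map $\tau$ from $K^0(\T^8)$ to integer sequences modulo eventually zero sequences.

The sequence of matrices $\Phi$ represents the image under $\pi$ of the projection
$$
p(\xi)\otimes\beta^\circ(x)+(1-p(\xi))\otimes\beta_\infty.
$$
Its class is $16+[p]\kappa$, where $\kappa:=[\beta^\circ(x)]-2$. The matrices $\Phi$ are within $o(1)$ of a lifting by projections. For large $T$, the eigenvalue count in the definition of the index therefore equals the rank of that lifting. Since $2|B|=16T^4$, we get $\iota=\tau([p]\kappa)$.

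Multiplication by $\beta^\circ(y/T)$ is a projection of rank $2T^4$, so $\tau(\kappa)=0$. Hence
\begin{equation}\label{eq:iota}
\iota=\tau\bigl(([p]-4)\kappa\bigr).
\end{equation}

\subsubsection*{Step 3: one variable.}
For $|x|\le1/2$ put $\varphi(x)=\frac\pi2(1-2|x|)$. Let $\rho(\xi,x)$ be the orthogonal projection of $\C^2$ onto the span of
$$
(\cos\varphi(x),\ \zeta\sin\varphi(x)),\qquad\zeta=1\text{ for }x\le0,\quad\zeta=e^{2\pi\mathrm i\xi}\text{ for }x\ge0.
$$
This is a continuous function on $\T^2$. In $\ell_2(\Z_T)\oplus\ell_2(\Z_T)$, with $\varphi_y=\varphi(y/T)$, the vectors
$$
\cos\varphi_y\,e_y\oplus\sin\varphi_y\,e_y\quad(-T/2<y\le0),\qquad
\cos\varphi_y\,e_y\oplus\sin\varphi_y\,e_{y+1}\quad(0\le y\le T/2)
$$
are orthonormal, because $\cos\varphi_0=\sin\varphi_{T/2}=0$. There are $T+1$ of them. Comparing the four matrix blocks shows that the projections onto their spans lift the image of $\rho$ under the one-variable version of $\pi$.

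Now let
$$
\lambda:=\prod_{a=1}^4\bigl([\rho(\xi_a,x_a)]-1\bigr)\in K^0(\T^8).
$$
Expanding the product and tensoring the liftings gives $\tau(\lambda)=((T+1)-T)^4=1$.

\subsubsection*{Step 4: comparison of classes.}
The Chern character of $[\rho]-1$ is an integer $r$ times a generator of $H^2(\T^2;\Z)$. Hence $\ch(\lambda)=\pm r^4\omega_\xi\omega_x$. By \eqref{eq:ch}, $\ch(([p]-4)\kappa)=2\omega_\xi\omega_x$. Therefore
$$
r^4([p]-4)\kappa=\pm2\lambda\qquad\text{in }K^0(\T^8).
$$
Applying $\tau$ and using \eqref{eq:iota} gives $r^4\iota=\pm2$. In particular $\iota\ne0$.
\end{proof}

\section{Verification of the parameter constraints}\label{app:params}

\begin{proof}[Proof of Lemma~\ref{lem:params}]
From \eqref{eq:params}, $M_k=2^{5^k}$ and $\theta_{k+1}=1/(22R_k)$. Since $R_{k+1}\ge2R_k$,
$$
\sum_{j>k}\theta_j\le\frac1{11R_k}.
$$
This gives $\Theta\le6/R_1$. As $b_k=2^{11R_k}$, it also gives the second condition in \eqref{eq:sep}. The first condition follows from $\sum_{j<k}5^j\le5^k/4$.

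By induction $5^k\le R_k$, so $R_{k+1}\le110R_k^2$. For large $R_1$ this implies $13R_k\le13R_{k+1}\le2^{R_k/2}$, which is \eqref{eq:N}.

Finally, with $R_1$ fixed, $\log R_k=O(k^2)$, whereas $\log M_k=5^k\log2$. For fixed $K$, the inequalities
$$
R_k^{1000}\le M_k,\qquad K\le M_k^{1/40},\qquad\max\{\ell_0,C_1K^2R_{k+1}^9\}\le M_k^{1/16}
$$
therefore hold for all large $k$. Since $M_k$ increases, these give \eqref{eq:K} and \eqref{eq:overlap}.
\end{proof}

\end{document}
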